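\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\m}{\mathfrak m}
\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}
\newcommand{\cc}{\mathfrak c}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}

\title[Components of moduli of Higgs $V$-bundles]{Components of moduli spaces of Higgs $V$-bundles for real simple Lie groups and arbitrary isotropy}
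\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the connected components of the space of representations of a cocompact Fuchsian group of positive genus in a real simple Lie group, with no condition on the images of the torsion elements. Every component contains a compact, a holomorphic or a generically magical variation of Hodge structure. For groups without a magical $\mathfrak{sl}_2$-triple, the topological type is a complete invariant of components. In genus at least two the moduli components are irreducible, and we count the exceptional ones for the split groups of types $A$, $D$, $E$ and $G$.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a compact Riemann surface of genus $g$ with marked points $x_1,\dots,x_s$, and let $M$ be the $V$-surface with cyclic isotropy of order $m_i$ at $x_i$. We assume that $M$ is hyperbolic, so that its fundamental group $\Gamma$ is a cocompact Fuchsian group. Let $G$ be a connected non-compact Lie group with finite centre whose complexified Lie algebra $\g=\kk\oplus\m$ is simple. The connected components of $\Hom(\Gamma,G)$ are those of the moduli space $\M(G)$ of polystable $G$-Higgs $V$-bundles $(E,\varphi)$ over $M$. These are parabolic Higgs bundles over $X$ whose weights at $x_i$ have denominator $m_i$.

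For $s=0$ the problem of counting components goes back to W. Goldman \cite{Go} and N. Hitchin \cite{Hi1,Hi2}. Hitchin's Morse theoretic method has been applied one family of groups at a time; see for instance \cite{Got,BGG,ABC}. S. Bradlow, B. Collier, O. Garc\'ia-Prada, P. Gothen and A. Oliveira \cite{BCGGO} traced all known components that are not explained by topology to \emph{magical} $\mathfrak{sl}_2$-triples. These exist exactly when $G$ is split, Hermitian of tube type, locally $\mathrm{SO}(p,q)$ with $p,q\ge2$, or a quaternionic form of $F_4,E_6,E_7,E_8$. They conjectured that there are no further components.

With torsion much less is known. M. Jankins and W. Neumann \cite{JN} treated $\mathrm{PSL}(2,\R)$. Parabolic $\mathrm U(p,q)$-Higgs bundles with generic weights are studied in \cite{GLM}, and Hitchin components of orbifolds in \cite{ALS}. G. Kydonakis, H. Sun and L. Zhao \cite{KSZ1,KSZ2} used $V$-bundles to define topological invariants and to count components for $\mathrm{Sp}(2n,\R)$ at maximal Toledo invariant. We take up their problem for all groups $G$, all Toledo invariants and all isotropy representations.

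The \emph{topological type} of $(E,\varphi)$ is the isomorphism class of the smooth $V$-bundle $E$; it includes the isotropy at each $x_i$. We call $(E,\varphi)$ \emph{ordinary} if $\varphi=0$, or if $G$ is Hermitian and $\varphi$ takes values in one of the two irreducible summands $\m_\pm$ of $\m$. The corresponding representations have relatively compact image, or admit an equivariant holomorphic or antiholomorphic map. A component is \emph{ordinary} if it contains an ordinary point, and \emph{exceptional} otherwise.

\begin{thm*}{\bf\ref{A}.}
Let $g\ge1$. Every exceptional component of $\M(G)$ contains a Hodge bundle whose Higgs field is magical at a general point of $M$.
\end{thm*}

\begin{thm*}{\bf\ref{B}.}
Let $g\ge1$. Each topological type has at most one ordinary component, unless $G$ is of tube type and the type is extremal (Definition \ref{extremal}). In particular, if $G$ has no magical triple, two representations of $\Gamma$ in $G$ lie in the same component if and only if they have the same topological type.
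\end{thm*}

The last statement covers, among others, $\mathrm{SU}(p,q)$ with $p\ne q$, $\mathrm{Sp}(p,q)$, $\mathrm{SU}^*(2n)$ and $\mathrm{SO}^*(4n+2)$. Theorem \ref{A} is false in genus zero (Remark \ref{zero}). In genus at least two we can also tell components apart.

\begin{thm*}{\bf\ref{C}.}
Let $g\ge2$ and $\g\ne\mathfrak{sl}_2$. Every connected component of $\M(G)$ is irreducible, and the minimal Hodge bundles in it form a non-empty connected set. If $G$ is not locally $\mathrm{SO}(p,p+1)$, the exceptional components correspond bijectively to the semistable magical isotopy classes of index zero.
\end{thm*}

The terms are defined in \S\ref{S2} and \S\ref{S6}. For most split groups this gives an explicit number.

\begin{thm*}{\bf\ref{D}.}
Let $G$ be adjoint and split, of type $A_n$ $(n\ge2)$, $D_n$ $(n\ge 4)$, $E_6$, $E_7$, $E_8$ or $G_2$. For $g\ge2$, the space $\M(G)$ has one ordinary component of each topological type and exactly
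\[c\prod_{i=1}^sN(m_i)\]
exceptional components. Here $c\in\{1,2,4\}$ depends only on $G$, and $N(m)$ is the lattice point count \eqref{N}. For $g=1$ the same product is an upper bound.
\end{thm*}

The number $N(m)$ grows like $m^{\rk\kk}$, and only $c$ of these components are Hitchin components of $M$.

At a stable point, a local minimum of the Hitchin function is recognized by the criterion of \cite{Hi2,BGG}: certain graded pieces of $\ad\varphi$ are isomorphisms. For arbitrary isotropy the minimum may be a singular point, and in genus one the criterion itself breaks down. We deal with both problems by twisting with flat torus bundles on $X$, which leaves the Hitchin function unchanged. A generic twist turns the study of the singularity into a convexity problem for weights, reminiscent of the balancing condition of \cite{KP}. Special twists supply the conditions that are missing in genus one. A Lie theoretic result, proved without classification in \S\ref{S3}, then identifies the Higgs field.

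Three things are left open. In genus one we do not prove that different exceptional minima lie in different components. Outside Theorem \ref{D} we give no numerical test for an isotopy class to be semistable. For $\mathrm{SO}(p,p+1)$ we do not parametrize the minimal sets.

\section{$G$-Higgs $V$-bundles and their moduli}\label{S2}

Write $M=[Y/F]$ for a finite group $F$ acting on a compact Riemann surface $Y$. Objects on $M$ are $F$-equivariant objects on $Y$, and $\omega$ is the canonical $V$-bundle. The Riemann--Roch formula \cite{FS} gives
\begin{equation}\label{RR}
\chi(N)\le\deg N+(1-g)\rk N
\end{equation}
for a vector $V$-bundle $N$, with equality exactly when $N$ is pulled back from $X$. From now on $g\ge1$.

Let $K$ be the complexification of a maximal compact subgroup of $G$. Let $\theta$ be the involution of $\g$ with eigenspaces $\kk$ and $\m$, and let $B$ be the Killing form. In the Hermitian case $\zeta$ is the central element of $\kk$ acting by $\pm1$ on $\m_\pm$.

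A \emph{$G$-Higgs $V$-bundle} $x=(E,\varphi)$ is a holomorphic principal $K$-bundle on $M$ with a section $\varphi\in H^0(E(\m)\otimes\omega)$. It is semistable or polystable when $(E(\g),\ad\varphi)$ is. Its deformation complex is
\[C=\big[E(\kk)\xrightarrow{\ad\varphi}E(\m)\otimes\omega\big].\]
Let $\h=\h_\kk\oplus\h_\m$ be the space of holomorphic sections of $E(\g)$ commuting with $\varphi$. Then $\HH^0(C)=\h_\kk$ and $\HH^2(C)=\h_\m^\vee$.

A \emph{grading} of $x$ is a holomorphic section $\psi$ of $E(\kk)$, semisimple with real eigenvalues, such that $[\psi,\varphi]=\varphi$. A \emph{Hodge bundle} is a Higgs bundle with a grading. We write $\kk_k,\m_k$ for the eigenspaces of $\ad \psi$ and call the eigenvalues \emph{weights}. Then
\[C=\bigoplus_k C_k,\qquad C_k=[E(\kk_k)\to E(\m_{k+1})\otimes\omega].\]

\subsection{Background}
We use the following standard results. On $M$ they are the $F$-equivariant forms of the results on $Y$; see \cite{GW,ALS,BGM}.

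\begin{enumerate}
\item[(F1)] $\M(G)$ is homeomorphic to the space of conjugacy classes of reductive representations of $\Gamma$ in $G$ \cite{Co,Si1,GGM}. The semistable objects of a given topological type form an open substack of finite type in the stack of Higgs bundles. Its closed points are the polystable objects. A semistable Hodge bundle degenerates, as a Hodge bundle, to a polystable one \cite{Si2,BCGT}.

\item[(F2)] The Hitchin function $f=\|\varphi\|^2$ is proper. For $t>0$ the function $t\mapsto f(E,t\varphi)$ is strictly increasing unless $(E,\varphi)$ is fixed by $\mathbb C^*$. A fixed point has a grading that is parallel and self-adjoint for the harmonic metric. The function $f$ is constant in connected families of Hodge bundles with fixed weights \cite{Hi1,Hi2,Si1}. In the Hermitian case $\|\varphi_+\|^2-\|\varphi_-\|^2$ is a fixed negative multiple of $\deg E(\m_+)$. So the ordinary points are those where $f$ attains its topological lower bound.

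\item[(F3)] At a polystable point $x$, a versal deformation space is the germ at $0$ of the cone $Z=q^{-1}(0)$, where $q:\HH^1(C)\to\HH^2(C)$ is the cup square. Near $x$, the space $\M(G)$ is $Z/\!\!/\Aut(x)$ \cite{GM,Si1,Si2}. The model is equivariant. At a Hodge bundle, scaling $\varphi$ by $t$ acts on $\HH^1(C_k)$ by $t^{-k}$, and $Z\cap\HH^1(C_0)$ describes the graded deformations.
\end{enumerate}

For (F3), note that the formality quasi-isomorphisms of \cite[\S2]{Si1} commute with $F$ and with the involution that cuts $C$ out of the deformation complex of $(E(\g),\ad\varphi)$.

\subsection{Twists}
Let $x$ be polystable, and let $*$ denote the adjoint for a harmonic metric. Let $\s\subset E(\g)$ be the sum of all Higgs subbundles isomorphic to $(L,0)$ with $L\in\Pic^0(X)$. In the flat bundle, $\s$ is the sum of the eigenspaces of the unitary characters of $\pi_1(X)$. So it is a bundle of reductive subalgebras. It is stable under $\theta$, under $*$ and under any grading, it commutes with $\varphi$, and $H^0(\s)=\h$.

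Given a compact torus of unitary automorphisms of $x$ and a homomorphism from $\pi_1(X)$ to this torus, we can \emph{twist} $x$ by the resulting flat bundle. The twist is locally isomorphic to $x$ as a harmonic bundle. It is therefore polystable with the same value of $f$, and it lies in the same component. Its bundle $\s$ is the twist of $\s$. If $u\in\h_\kk$ is self-adjoint and acts on a line $L\subset\s$ of degree zero by a non-zero scalar, then a suitable twist by $\exp(i\R u)$ makes $L$ trivial.

\begin{lem}\label{sign}
Let $x$ be semistable and let $N\subset E(\g)$ be a non-zero subbundle commuting with $\varphi$. Then $\chi(N)\le0$. If equality holds, then $g=1$ and $N$ contains a line bundle from $\Pic^0(X)$. If in addition $x$ is polystable, then $N\subset\s$.
\end{lem}

\begin{proof}
Every subsheaf of $N$ is $\varphi$-invariant and so has degree at most $0$. By \eqref{RR}, $\chi(N)\le0$. Equality forces $g=1$ and makes $N$ a semistable bundle of degree $0$ on $X$, which is polystable if $x$ is. Stable bundles of degree $0$ on an elliptic curve have rank one.
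\end{proof}

For a semistable Hodge bundle, let $N_k$ and $N'_k$ be the kernels of $\ad\varphi$ on $E(\kk_k)$ and $E(\m_{-k-1})$. The cokernel of $C_k$ is an extension of $N_k'^\vee\otimes\omega$ by a torsion sheaf $T_k$. Hence
\begin{equation}\label{chi}
\chi(C_k)=\chi(N_k)+\chi(N'_k)-h^0(T_k),
\end{equation}
and none of the three terms is positive.

\begin{defn}
A semistable Hodge bundle is \emph{minimal} if $\chi(C_k)=0$ for all $k>0$.
\end{defn}

Ordinary points are minimal, with $\psi=0$ or $\psi=\pm\zeta$. For $g\ge2$, minimality means that for every $k>0$ the complex $C_k$ pushes forward to an isomorphism of vector bundles on $X$.

\section{A characterization of magical triples}\label{S3}

Let $\psi\in\kk$ be semisimple with real eigenvalues and let $0\ne e\in\m_1$. Let $(e,h,\bar e)$ be an $\mathfrak{sl}_2$-triple with $h\in\kk_0$ and $\bar e\in\m_{-1}$. Let $\cc=\cc_\kk\oplus\cc_\m$ be its centralizer, and put $z=\psi-h/2\in\cc_\kk$.

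A \emph{string} is an irreducible $\mathfrak{sl}_2$-submodule of $\g$ whose highest vector, the \emph{top}, is an eigenvector of $\theta$ and of $z$. It has \emph{spin} $j$ if its dimension is $2j+1$, and its \emph{charge} is the eigenvalue of $z$. The weight vectors of a string lie alternately in $\kk$ and $\m$, and $\g$ is a direct sum of strings.

We call $e$ \emph{magical} if all spins are integers, $\cc_\m=0$, and all tops of positive spin lie in $\m$. This says that the triple is magical in the sense of \cite{BCGGO}, with canonical real form $G$.

\begin{prop}\label{Lie}
Assume that $\ker(\ad e)\cap\kk_k\subset\cc$ for all $k>0$.
\begin{enumerate}
\item $\cc_\m=\cc_+\oplus\cc_-$, where $\cc_\pm$ are the parts of positive and of negative weight. Both are stable under $\cc_\kk$.
\item Suppose that $\cc_\m$ is zero or has a weight in $[-1,1]$. Then either $e$ is magical, or $G$ is Hermitian and $e\in\m_\pm$.
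\end{enumerate}
\end{prop}

\begin{proof}
By assumption, a string of spin $j>0$ with top in $\kk$ has charge at most $-j$. The form $B$ pairs strings of opposite charges. Their tops have the same $\theta$-type if $j$ is an integer, and opposite types otherwise. Hence all tops of positive integer spin lie in $\m$. Moreover, the strings of non-integer spin span $W=W^+\oplus W^-$, where strings in $W^+$ have top in $\m$ and charge at least $j$, while strings in $W^-$ have top in $\kk$ and charge at most $-j$.

An element of $\cc_\m$ sends a top to a top of the same spin and opposite type. So it kills the strings of positive integer spin and exchanges $W^+$ and $W^-$. The strings of positive spin generate an ideal, hence all of $\g$, so $\cc_\m$ acts faithfully on $W$. A vector of $\cc_\m$ of weight $\ge0$ kills $W^+$, and one of weight $\le0$ kills $W^-$. Thus the weight $0$ does not occur, and $\cc_\pm$ is the annihilator of $W^\pm$ in $\cc_\m$. This proves (1). It also shows that $e$ is magical if $W=0$.

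Assume $W\ne0$. Choose an antilinear anti-involution $*$ of $\g$ commuting with $\theta$, such that $e^*=\bar e$, $z^*=z$, and $\langle u,v\rangle=B(u,v^*)$ is positive definite. We first show that every string in $W$ has spin $\frac12$.

\emph{Case 1: some non-zero $y\in\cc_\m$ has weight in $[-1,1]$.} Exchanging strings of spin $j$ between $W^+$ and $W^-$ changes the charge by at least $2j$. So $y$ kills all strings of spin $j\ge1$. In particular it commutes with the subalgebra $\g'$ generated by the strings of positive integer spin. Let $W'$ be the largest $\g'$-submodule of $W$ on which $h$ has only the eigenvalues $\pm1$. It contains $[y,W]\neq0$ and is stable under $\cc$ and $*$. So it is a module over the integer spin part $\g'+\cc$ of $\g$. By invariance of $B$, it commutes with its orthogonal complement in $W$. Hence $W'+[W',W']$ is an ideal, and $W'=W$.

\emph{Case 2: $\cc_\m=0$.} Let $S\subset W^+$ be a string with orthonormal basis $v_1,\dots,v_d$. Let $\sigma$ be an antiunitary $\mathrm{SU}(2)$-equivariant map of $S$ with $\sigma^2=-1$. Consider the equivariant map $\mathrm{End}(S)=S\otimes\bar S\to\g$ given by $u\otimes\bar v\mapsto[u,v^*]$. It sends the highest vectors of even spin into $\kk$, so it kills the summands of positive even spin. The symplectic transpose acts on the summand of spin $J$ by $(-1)^J$. Therefore
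\begin{equation}\label{rel}
[u,v^*]+[\sigma v,(\sigma u)^*]=\langle u,v\rangle\,c_0,\qquad c_0=\frac2d\sum_i[v_i,v_i^*].
\end{equation}
Here $c_0^*=c_0$, and $c_0\ne0$ because $B(c_0,z)$ is twice the charge of $S$. The element $\sum_i[v_i,\sigma v_i]$ lies in $\cc_\m$, so it vanishes. The Jacobi identity reads
\[B([u,v^*],[u',v'^*])=B([u',v^*],[u,v'^*])+\langle[u,u'],[v',v]\rangle .\]
Put $R=\sum_{i,l}\|[v_i,v_l^*]\|^2$, and sum the identity over $(u,v,u',v')=(v_i,v_l,\sigma v_i,\sigma v_l)$. The last term sums to zero. Replacing the basis $v_l$ by $\sigma v_l$ shows that the middle sum is minus the left one. So the left sum vanishes, which by \eqref{rel} means
\[R=\tfrac d2\|c_0\|^2.\]
Summing instead over $(v_i,v_l,v_l,v_i)$ gives $R\ge\frac{d^2}4\|c_0\|^2$. Hence $d=2$.

In both cases $\g=W+[W,W]$. So all integer spins are $0$ or $1$, and $[W,W]$ acts faithfully on $W$. Define a linear map $D$ of $\g$ to be $\pm1$ on $W^\pm$, $\pm2$ on $\cc_\pm$, and $0$ on $\cc_\kk$ and on the strings of spin one.

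A top of spin one lies in $\m$. It kills the tops of $W$ and sends lowest vectors to tops, so it preserves $W^+$ and $W^-$. The same then holds for its whole string. Hence $[D,\ad y]=\ad(Dy)$ on $W$ for all $y\in[W,W]$. Together with faithfulness and the fact that $D$ is skew for $B$, this shows that $D$ preserves the form $B([\cdot,\cdot],\cdot)$. So $D$ is a derivation. It commutes with $\theta$, so it is given by an element of $\kk$.

The element $(h+D)/2$ kills $\cc_\kk$, the middle vectors of spin one, the tops of $W^-$ and the lowest vectors of $W^+$. These span $\kk$. Thus $(h+D)/2$ is central in $\kk$, and it acts on $e$ by $1$. So $G$ is Hermitian and $e\in\m_\pm$.
\end{proof}

\section{Bott--Morse theory on $\M(G)$}\label{S4}

\begin{lem}\label{convex}
Let $x$ be a local minimum of $f$ such that $\Aut(x)^0$ is a torus $T$. Then $x$ has a parallel self-adjoint grading for which it is minimal and all weights of $\h_\m$ lie in $[-1,1]$.
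\end{lem}

\begin{proof}
By (F2), $x$ has a parallel self-adjoint grading $\psi$. It normalizes $T$ and hence commutes with it. For every self-adjoint $u\in\operatorname{Lie}T$, the section $\psi+u$ is another such grading. Let $\mu(u)$ be the largest $k$ with $\HH^1(C_k)\ne0$ for this grading, or $-\infty$ if $\HH^1(C)=0$. It is a maximum of finitely many affine functions of $u$.

For any of these gradings, the weights of $\h_\m$ are symmetric about $0$, because $B$ is non-degenerate on $\h_\m$. If $\beta$ is one of them, then $\HH^1(C_{\beta-1})\ne0$. Indeed, $\h_\m\otimes H^0(\omega)$ is a summand of $\HH^1(C)$, and $g\ge1$. As $\HH^2(C_k)$ is dual to the part of $\h_\m$ of weight $-k-1$, we get
\begin{equation}\label{H2}
\HH^2(C_k)\ne0\ \Longrightarrow\ \HH^1(C_k)\neq0 .
\end{equation}
Also $\HH^0(C)$ has weight $0$. So it suffices to find $u$ with $\mu(u)\le0$.

Suppose there is none. Change $\psi$ so that $\mu$ attains its minimum $\mu_0>0$ at $u=0$, and put $V=\HH^1(C_{\mu_0})$. The convex hull of the $T$-weights of $V$ contains $0$, since otherwise $\mu$ could be lowered. So some non-constant $T$-invariant monomial is non-zero at a general $v\in V$.

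By \eqref{H2}, $q(V)\subset\HH^2(C_{2\mu_0})=0$. Hence by (F3) a small general $v\in V$ defines a point $y\ne x$ of $\M(G)$ near $x$, and $t\cdot y\to x$ as $t\to\infty$. By (F2), $f(y)<f(x)$. This is a contradiction.
\end{proof}

\begin{thm}\label{A}
Let $g\ge1$. On every component of $\M(G)$, the function $f$ attains its minimum at a minimal Hodge bundle which is ordinary or whose Higgs field is magical at a general point of $M$.
\end{thm}

\begin{proof}
Take a point where $f$ attains its minimum on the component, and a maximal torus $T$ of its automorphism group. All its twists by $T$ are again minima. For a general twist, no line of $\s$ of non-zero $T$-weight is trivial, so $\Aut^0=T$. Let $x$ be a twist with $\Aut(x)^0=T$. \emph{If some such twist has $\h_\m\ne0$, we choose $x$ with this property.} Give $x$ the grading of Lemma \ref{convex}, and assume $\varphi\ne0$.

Let $p$ be a general point and $e=\varphi(p)$. By \eqref{chi} and Lemma \ref{sign},
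\begin{equation}\label{ker}
\ker(\ad e)\cap(\kk_k\oplus\m_{-k-1})\subset\s_p\qquad(k>0).
\end{equation}
The centralizer of $\s_p$ in $\g$ is reductive, is stable under $\theta$ and $\psi$, and contains $e$. Choose the triple $(e,h,\bar e)$ of \S\ref{S3} inside it. Then $\s_p\subset\cc$, so Proposition \ref{Lie} applies. It remains to check the hypothesis of its part (2).

Suppose that $\cc_\m\ne0$ and that it has no weight in $[-1,1]$. Then $\h_\m=0$ by Lemma \ref{convex}. By \eqref{ker} we have $\cc_-\subset\s_p$, and by duality $\cc_\m=\s_p\cap\m$. Let $\s_+$ be the part of $\s\cap E(\m)$ of positive weight. By Proposition \ref{Lie}(1) it is stable under $\s_\kk=\s\cap E(\kk)$. Define a holomorphic section $u$ of $\s_\kk$ by
\[B(u,y)=\operatorname{tr}(\ad y\,|\,\s_+)\qquad(y\in\s_\kk).\]
It is self-adjoint and central in $\s_\kk$, and it lies in $\h_\kk=\operatorname{Lie}T$. It is non-zero: the derivation $\ad\psi$ of $\s_p$ vanishes on the centre, so it is induced by an element of $\s_p\cap\kk$, and this element has positive trace on $\s_+$.

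Now $\operatorname{tr}(\ad u\,|\,\s_+)=B(u,u)>0$, so $u$ acts by a non-zero scalar on some line $L\subset\s_+$ of degree zero. Twist by $\exp(i\R u)$ so that $L$ becomes trivial. This does not change $\s_\kk$. The new point therefore has $\Aut^0=T$ and $\h_\m\ne0$, contrary to the choice of $x$.
\end{proof}

\begin{rem}\label{zero}
Let $\Gamma$ be a hyperbolic triangle group of type $(2,m_2,m_3)$, and consider its Fuchsian representation in $\mathrm{SO}_0(2,1)\subset\mathrm{PU}(2,1)$. It is irreducible, and $H^1(\Gamma,\mathfrak{su}(2,1))$ has dimension $4+6+6-16=0$. So it is an isolated point of the moduli space. It is not ordinary, and $\mathrm{PU}(2,1)$ has no magical triple. Thus Theorem \ref{A} fails for $g=0$.
\end{rem}

\section{Ordinary components}\label{S5}

\subsection{Isotopy classes}
Fix $\psi\in\kk$ as in \S\ref{S3}, with centralizer $K_0\subset K$ and open $K_0$-orbit $O\subset\m_1$. Let $\mathfrak N$ be the stack of Hodge bundles of type $\psi$ whose Higgs field lies generically in $O$. At its points $C_0$ has torsion cokernel, so $\HH^2(C_0)=0$ and $\mathfrak N$ is smooth. Therefore \emph{the semistable locus of each connected component of $\mathfrak N$ is irreducible or empty}.

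These components have a topological description. Consider a smooth $K_0$-bundle $E$ on $M$. An \emph{admissible section} is a smooth section $\varphi$ of $E(\m_1)\otimes\omega$ that lies in $O$ outside a finite set containing the $x_i$, together with a holomorphic structure on $E$ near this set for which $\varphi$ is holomorphic. An \emph{isotopy} is a continuous family of such data.

Where $\varphi\in O$, the map $\ad\varphi:\kk_0\to\m_1$ is onto. By a partition of unity, the holomorphic structures on $E$ that extend the given germs and make $\varphi$ holomorphic form a non-empty affine space, also in families. So the connected components of $\mathfrak N$ are the isotopy classes of admissible sections, up to isomorphism. We call a class \emph{semistable} if it contains a semistable Hodge bundle.

\subsection{The Hermitian case}
Let $G$ be Hermitian and $\psi=\zeta$, so that $K_0=K$ and $\m_1=\m_+$. We recall some facts from \cite{Lo}. The group $K$ has finitely many orbits in $\m_+$. If $G$ is not of tube type, $\m_+\setminus O$ has codimension at least $2$. If $G$ is of tube type, $\m_+\setminus O$ is the zero set of an irreducible semi-invariant polynomial $\Delta$. In that case $O$ retracts onto the Shilov boundary, and $\Delta$ induces an isomorphism $\pi_1(O)\cong\Z$.

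\begin{lem}\label{full}
A polystable Hodge bundle of type $\zeta$ can be joined, through semistable Hodge bundles of type $\zeta$, to a point of $\mathfrak N$.
\end{lem}

\begin{proof}
Consider pairs $(x,b)$, where $x=(E,\varphi)$ is obtained from the given bundle by successive twists and $b\in\h$ is a section of $E(\m_+)$. Choose a pair for which the centralizer of $b$ in $\m_-$ has least dimension. Let $\eta\ne0$ be a holomorphic $1$-form on $X$, so small that $x'=(E,\varphi+b\eta)$ is semistable. We claim:
\begin{equation}\label{noL}
\text{no non-zero map }L\to E(\m_-)\text{ with }L\in\Pic^0(X)\text{ commutes with the Higgs field of }x'.
\end{equation}

Let $y$ be such a map. Both $\s$ and $\s^\perp$ are preserved by $\varphi$ and $b$. The kernels of the powers of $\ad b$ filter $(\s^\perp,\varphi+b\eta)$ with quotients that are summands of $(\s^\perp,\varphi)$, and these receive no map from $(L,0)$. So $y$ takes values in $\s$, is parallel, and commutes with $b$.

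Since $\m_+$ is abelian, $u=[y^*,y]\in\h_\kk$ commutes with $b$. As $B([u,y],y^*)=-B(u,u)\ne0$, some eigencomponent $y_1$ of $y$ under $\ad u$ has a non-zero eigenvalue. After a twist by $\exp(i\R u)$, both $b$ and $y_1$ belong to $\h$, and they commute.

For $v\in\m_+$ and $w\in\m_-$ the Jacobi identity gives $\|[v,w]\|^2=B([v,v^*],[w^*,w])$. Hence
\[\|[b+y_1^*,w]\|^2=\|[b,w]\|^2+\|[y_1^*,w]\|^2 .\]
So the centralizer of $b+y_1^*$ in $\m_-$ lies in that of $b$ and does not contain $y_1$. This contradicts the choice of $(x,b)$, and proves \eqref{noL}.

Property \eqref{noL} is open, because $\Pic^0(X)$ is compact. For $L=\mathcal O$ it says that $\HH^2(C_0)=0$. So the stack of Hodge bundles of type $\zeta$ is smooth near $x'$. Move to a nearby point at which the orbit of the general value of the Higgs field has locally maximal dimension, and let $N$ be the kernel of $\ad\varphi$ on $E(\m_-)$ there.

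If $N\ne0$, then $\chi(N)<0$ by Lemma \ref{sign} and \eqref{noL}, so $H^0(N^\vee\otimes\omega)\neq0$. The map $\HH^1(C_0)\to H^0(N^\vee\otimes\omega)$ is onto. So some deformation moves the general value of $\varphi$ transversally to its orbit, hence into a larger orbit. This is impossible. Thus $N=0$, which means that $\varphi$ lies generically in $O$.
\end{proof}

Fix a topological type with $\deg E(\m_+)\ne0$, and choose the sign of $\zeta$ so that this degree is negative. By (F2), the ordinary points of this type are the Hodge bundles of type $\zeta$. Suppose that $G$ is of tube type. Then $\Delta(\varphi)$ is a section of a line $V$-bundle $\mathcal L$ whose degree depends only on the type. Let $\nu_i\le\infty$ be the least order of vanishing of $\Delta(\varphi)$ at $x_i$, in a uniformizing coordinate, among all equivariant holomorphic germs $\varphi$. It depends only on the isotropy at $x_i$.

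\begin{defn}\label{extremal}
Put $d=\deg\mathcal L-\sum_i\nu_i/m_i$. The type is \emph{extremal} if $d=0$.
\end{defn}

For $s=0$ this means that the Toledo invariant is maximal.

\begin{thm}\label{B}
Let $g\ge1$. Each topological type that is not extremal has at most one ordinary component. If $G$ has no magical triple, the components of $\M(G)$ are distinguished by their topological types.
\end{thm}

\begin{proof}
The second statement follows from the first and Theorem \ref{A}. If $G$ is not Hermitian, or if $\deg E(\m_+)=0$, the ordinary points have $\varphi=0$. They come from an open substack of the smooth connected stack of $K$-bundles of the given type, so they form a connected set.

In the remaining case, by Lemma \ref{full}, it suffices to show that any two admissible sections $\varphi_0,\varphi_1$ on the same smooth bundle are isotopic up to gauge. After a gauge transformation, their holomorphic structures agree near the $x_i$.

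Suppose that $G$ is not of tube type. Then $\m_+\setminus O$ has real codimension at least $4$. Perturb the path $(1-t)\varphi_0+t\varphi_1$, including its ends, among sections that are holomorphic near the $x_i$. By transversality, a general perturbation lies in $O$ on the three-dimensional manifold $(X\setminus\{x_i\})\times[0,1]$. This gives the isotopy.

Suppose that $G$ is of tube type. After a small isotopy, $\Delta(\varphi_0)$ and $\Delta(\varphi_1)$ vanish to order $\nu_i$ at $x_i$ and have $d$ other zeros, all simple. By hypothesis $d\ge1$. Let $\Sigma$ be the smooth locus of $\{\Delta=0\}$, which is connected. The germs of order $\nu_i$ at $x_i$ form a connected set, and so do the germs with a simple zero. We may therefore assume that the two sections have the same zeros $p_1,\dots,p_d$ and agree on small discs around all the $x_i$ and $p_j$.

On the complement $X'$ of these discs they are sections of a bundle with fibre $O$. The first obstruction to a homotopy relative to the boundary lies in
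\[H^1(X',\partial X';\pi_1(O))=H_1(X',\Z).\]
Rotating the germ at $p_1$ changes this obstruction by the class of a small circle about $p_1$. Dragging $p_1$ along a loop changes it by the class of the loop, up to sign and to multiples of that circle. So we can make it vanish.

After a further homotopy, the sections agree outside an annulus around $p_1$, where they differ by an element of $\pi_2(O)$. The core of the annulus maps to a generator of $\pi_1(O)=\Z$. So the remaining obstruction lies in the coinvariants of $\pi_2(O)$ under $\pi_1(O)$, that is, in $H_2(O,\Z)$.

The complement of $O\cup\Sigma$ in $\m_+$ has complex codimension at least $2$, so $H_2(O\cup\Sigma,\Z)=0$. Hence every class in $H_2(O,\Z)$ is the tube over a loop in $\Sigma$. Since $\Delta$ is a submersion along $\Sigma$, we can move the germ at $p_1$ around such a loop while keeping $\Delta(\varphi)$ fixed. This leaves the first obstruction zero and changes the second by the class of the tube. So the second obstruction can be removed as well.
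\end{proof}

\section{Connected components in genus at least two}\label{S6}

In this section $g\ge2$ and $\g\ne\mathfrak{sl}_2$.

\begin{prop}\label{irr}
At every polystable point, the cone $Z$ of \textup{(F3)} is irreducible.
\end{prop}

\begin{proof}
The equations of $Z$ are the quadratic forms $q_\xi=\langle q,\xi\rangle$ with $\xi\in\h_\m$. Let $C^-=[E(\m)\to E(\kk)\otimes\omega]$ be the Serre dual of $C$. The rank of $q_\xi$ is the rank of $\ad\xi:\HH^1(C)\to\HH^1(C^-)$.

Split the adjoint Higgs bundle as $(\h\otimes\mathcal O)\oplus\mathcal G$. Let $o(\xi)=\frac12\dim[\h,\xi]$ be the dimension of the $\Aut(x)$-orbit of $\xi$. The first summand contributes $2g\,o(\xi)$ to the rank.

The semisimple part $\xi_s$ lies in the closure of the orbit of $\xi$ \cite{KR}. So the second summand contributes at least as much for $\xi$ as for $\xi_s$. On the summand $\mathcal F=[\xi_s,\mathcal G]$ the map $\ad\xi_s$ is invertible and exchanges $C$ and $C^-$. By \eqref{RR}, its contribution is at least
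\[-\tfrac12\big(\chi(\mathcal F)+\chi(\mathcal F^\vee)\big)\ge(g-1)\rk\mathcal F.\]
Consequently
\begin{equation}\label{rank}
\rk q_\xi\ge4\,o(\xi)\qquad\text{and}\qquad\rk q_\xi\ge2\,o(\xi)+\dim[\g,\xi_s].
\end{equation}

Partition a Cartan subspace of $\h_\m$ according to which of its weights on $\g$ vanish. Each piece is open in a linear subspace $\mathfrak a$. By \cite{KR}, the set $\h_\m\setminus0$ is a finite union of constructible sets $S$, on each of which $\xi_s$ is conjugate into one piece and the nilpotent part lies in one orbit of its centralizer. Then $\dim S\le o(\xi)+\dim\mathfrak a$ for $\xi\in S$.

If $\mathfrak a\ne0$, then $\dim[\g,\xi_s]$ is twice the dimension of the nilradical of a proper parabolic subalgebra of $\g$. This nilradical contains at least $\dim\mathfrak a$ simple root spaces. It also contains the highest root, which is not simple. So $\dim[\g,\xi_s]>2\dim\mathfrak a$. If $\mathfrak a=0$, then $o(\xi)>0$. In both cases \eqref{rank} gives
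\[\rk q_\xi>2\dim S\qquad(\xi\in S).\]

We finish with the familiar count of points by characters, as in \cite{Ha}. Put $n=\dim\HH^1(C)$ and $r=\dim\h_\m$. Spread the data out and specialize to a finite field $\mathbb F_Q$ of large characteristic, with a non-trivial additive character $\lambda$. The Gauss sum $\sum_v\lambda(q_\xi(v))$ has absolute value $Q^{n-\rk q_\xi/2}$. Hence, as $\mathbb F_Q$ runs through finite extensions,
\[\#Z(\mathbb F_Q)=Q^{-r}\sum_\xi\sum_v\lambda(q_\xi(v))=Q^{n-r}\big(1+O(Q^{-1/2})\big).\]
Every component of $Z$ has dimension at least $n-r$. By the Lang--Weil estimate there is only one.
\end{proof}

A \emph{magical isotopy class} is an isotopy class of admissible sections for $\psi=h/2$, where $(e,h,\bar e)$ is a magical triple, taken up to $K$-conjugacy, and $\psi\ne\pm\zeta$. Its \emph{index} is the integer $-\sum_{k>0}\chi(C_k)$.

We need two facts from the classification in \cite{BCGGO}. Suppose that $G$ is not locally $\mathrm{SO}(p,p+1)$. First, the centralizer of a magical triple is semisimple or zero. Second, if $G$ is Hermitian and $h/2\ne\pm\zeta$, then the triple is principal in $\mathfrak{sp}(2n,\R)$ with $n\ge3$.

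\begin{thm}\label{C}
Let $g\ge2$ and $\g\ne\mathfrak{sl}_2$.
\begin{enumerate}
\item Every connected component of $\M(G)$ is irreducible. The points in it that admit a minimal grading form a non-empty connected set, on which $f$ is constant.
\item The ordinary components of an extremal type correspond bijectively to the semistable isotopy classes of admissible sections of $E(\m_+)\otimes\omega$.
\item If $G$ is not locally $\mathrm{SO}(p,p+1)$, the exceptional components correspond bijectively to the semistable magical isotopy classes of index zero.
\end{enumerate}
\end{thm}

\begin{proof}
(1) If two irreducible components of the semistable stack meet, they meet at a closed point. Proposition \ref{irr} excludes this, since an irreducible cone has a single branch at its vertex. So connected components are irreducible.

Let $\mathfrak U$ be a non-empty open substack of the stack of minimal Hodge bundles of some type $\psi$. Let $P\subset K$ be the parabolic subgroup with Lie algebra $\kk_{\le0}$. Let $\mathfrak U^+$ be the stack of $P$-bundles with a Higgs field in $\m_{\le1}$ whose associated graded object lies in $\mathfrak U$. Such a Higgs bundle $y$ is semistable, and $t\cdot y$ tends to its graded object as $t\to0$.

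The relative deformation complex of the map from $\mathfrak U^+$ to the semistable stack is filtered by the $C_k$ with $k>0$. These have no hypercohomology, so the map is \'etale. Its image is therefore dense in every component that it meets. This proves:
\begin{equation}\label{meet}
\text{if }\mathfrak U\text{ and }\mathfrak U'\text{ map to the same component of }\M(G),\text{ their images meet.}
\end{equation}
Apply this to connected components of the stacks of minimal Hodge bundles. By (F1) and (F2), their images are connected sets of minimal points on which $f$ is constant. Together with Theorem \ref{A}, this gives (1). In particular, all minimal points of an ordinary component are ordinary.

(2) By Lemma \ref{full}, every ordinary component arises from a semistable class. If two classes give the same component, then by \eqref{meet} their closures share a polystable Hodge bundle $x$ of type $\zeta$. These closures are irreducible components of the stack of semistable Hodge bundles of type $\zeta$, whose local model at $x$ is $Z\cap\HH^1(C_0)$. Since $C_k=0$ for $k>0$, this cone is the image of $Z$ under $v\mapsto\lim_{t\to0}t\cdot v$. So it is irreducible, and the two classes coincide.

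(3) Let $x$ be a minimal Hodge bundle, and let $e$ be the value of $\varphi$ at a point other than the $x_i$. Then $\ad e:\kk_{>0}\to\m_{>1}$ is an isomorphism. Suppose $e\ne0$. The space $\cc_\m$ meets $[e,\kk]$ trivially, so its weights lie in $[-1,1]$, and Proposition \ref{Lie}(2) applies. Moreover, $\cc_\kk$ has no positive weights, so $z$ is central in $\cc_\kk$. If $e$ is magical, this forces $z=0$. Then $\psi=h/2$ and $e\in O$. Thus every minimal Hodge bundle that is not ordinary belongs to a magical class of index zero.

Conversely, take a semistable member of such a class, and let $x$ be its polystable degeneration, which is minimal. Its Higgs field is non-zero, because $\kk_{>0}\ne0$. It does not lie in $\m_\pm$, since this would force $\m_{>1}\subset\m_\pm$, whereas for the principal triple of $\mathfrak{sp}(2n,\R)$ the two summands have top weights $2n-1$ and $2n-3>1$. So $x$ is not ordinary, and by (1) its component is exceptional. By the previous paragraph $x$ lies in $\mathfrak N$, hence in the given class.

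Finally, suppose that two classes give the same component. By \eqref{meet} they contain the same polystable Higgs bundle, with gradings $\psi$ and $\psi'$. The difference $\psi-\psi'$ lies in $\h_\kk$, which has weight $0$ for $\psi$. At a general point it therefore lies in $\ker(\ad e)\cap\kk_0=\cc$. It also equals $(h-h')/2\in[e,\g]$. Hence it vanishes, and the classes coincide.
\end{proof}

\begin{rem}
For $s=0$ and $G$ as in (3), the proof shows that an exceptional minimum has $\varphi\in O$ at every point. It then lies in the image of the Cayley map of \cite{BCGGO}, as conjectured there. The new components for $s>0$ arise because $\varphi$ may leave $O$ at the marked points.
\end{rem}

\section{The case of split groups}\label{S7}

Let $G$ be adjoint and split, of type $A_n$ $(n\ge2)$, $D_n$ $(n\ge4)$, $E_6$, $E_7$, $E_8$ or $G_2$. It is not Hermitian, and its only magical triples are the principal ones \cite{BCGGO}. By \cite{KR} these form $c$ conjugacy classes under $K$, where $c$ is the number of components of the group of real points of the adjoint algebraic group. Thus $c=1$ for $A_{2n},E_6,E_8,G_2$, while $c=4$ for $D_{2n}$ and $c=2$ otherwise.

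For $\psi=h/2$ the group $K_0$ is a torus of dimension $\ell=\rk\kk$. The space $\m_1$ is a sum of $\ell$ lines, whose characters $\alpha_1,\dots,\alpha_\ell$ form a basis of the character lattice. For $a\in\R^\ell$ and $\alpha=\sum n_j\alpha_j$, put $a(\alpha)=\sum n_ja_j$. Summing over the characters of $K_0$ with multiplicity, define
\[\iota(a)=\sum_{\alpha\text{ in }\m_{>1}}\big(\lceil a(\alpha)\rceil-1\big)-\sum_{\alpha\text{ in }\kk_{>0}}\lfloor a(\alpha)\rfloor\]
and
\begin{equation}\label{N}
N(m)=\#\Big\{a\in\big\{\tfrac1m,\tfrac2m,\dots,1\big\}^\ell:\ \iota(a)=0\Big\}.
\end{equation}

\begin{thm}\label{D}
For $g\ge1$, the space $\M(G)$ has exactly one ordinary component of each topological type. The number of exceptional components is $c\prod_{i=1}^sN(m_i)$ if $g\ge2$, and is at most this number if $g=1$.
\end{thm}

\begin{proof}
By \eqref{RR}, the unstable Harder--Narasimhan strata of $K$-bundles have positive codimension. So every type contains a semistable $K$-bundle. As $K$ is semisimple, this gives an ordinary point, and Theorem \ref{B} gives the first statement.

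Fix a class of principal triples. A point of $\mathfrak N$ consists of line $V$-bundles $E(\alpha_j)$ and non-zero sections $\varphi_j$ of $E(\alpha_j)\otimes\omega$. Up to isomorphism, it is an arbitrary $\ell$-tuple of effective divisors on $M$. At a point $p$ with isotropy of order $m\ge1$ and uniformizing coordinate $w$, put
\[a_j=\frac{\operatorname{ord}_w\varphi_j+1}{m}.\]
Choose an invariant meromorphic frame of $E$ in which $\varphi=e\,dw/w$. In the coordinate $w^m$ of $X$, invariant sections of $E(\alpha)$ then have poles of order at most $\lfloor a(\alpha)\rfloor$. Those of $E(\alpha)\otimes\omega$, divided by $dw/w$, have poles of order at most $\lceil a(\alpha)\rceil-1$.

The map $\ad e:\kk_{>0}\to\m_{>1}$ is an isomorphism. So the push-forward of $\bigoplus_{k>0}C_k$ to $X$ is injective, and its cokernel has length $\iota(a)\ge0$ at $p$. The index is the sum of these lengths.

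Raising $a_j$ by $1$ adds to $\iota$ a constant $r_j\ge0$, namely the length at an unmarked point where $\varphi_j$ has a simple zero and the other coordinates do not vanish. If $r_j$ were zero, the value $e_1$ of $\varphi$ at such a point would map $\kk_{>0}$ isomorphically onto $\m_{>1}$. By Proposition \ref{Lie}, $e_1$ would be magical, hence principal. This is absurd, since its $j$-th coordinate vanishes. So $r_j>0$.

It follows that the index is zero exactly when $a\in(0,1]^\ell$ and $\iota(a)=0$ at every point. Then the $\varphi_j$ vanish only at the $x_i$. There are $\prod_iN(m_i)$ such Hodge bundles, and each is its own isotopy class. With Theorem \ref{A}, where $\psi=h/2$ because $\cc=0$, this gives the upper bound for $g\ge1$.

If $g\ge2$, each of these bundles satisfies
\[\deg E(\alpha_j)=-(2g-2)-\sum_i\big(1-a_j(x_i)\big)<0 .\]
A parabolic subalgebra containing the principal nilpotent $e$ contains the Borel subalgebra $\g_{\ge0}$. So every parabolic reduction of $E(\g)$ compatible with $\varphi$ is a standard one, and its non-trivial dominant characters have negative degree. Hence these Hodge bundles are stable, and Theorem \ref{C}(3) completes the proof.
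\end{proof}

The Hitchin components of $M$ correspond to $a_j(x_i)=1/m_i$ for all $i$ and $j$. Every $a$ with sufficiently small positive coordinates satisfies $\iota(a)=0$, so $N(m)$ has order of growth $m^\ell$.

For $G_2$, let $\alpha_1$ be the short simple root. Then $\iota(a)$ is the number of integers in the two open intervals
\[(a_1+a_2,\ 2a_1+a_2)\qquad\text{and}\qquad(3a_1+a_2,\ 3a_1+2a_2).\]
One finds $N(2)=2$ and $N(3)=4$. The solutions for $m=3$ are $(\frac13,\frac13)$, $(\frac13,1)$, $(\frac23,\frac13)$ and $(1,1)$. So a $V$-surface of genus $g\ge2$ with $s$ marked points of order $3$ has exactly $4^s$ exceptional $G_2$-components, one of which is the Hitchin component.

\end{document}
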